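# Tight space bounds for streaming pattern matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Porat and Porat showed in 2009 that a pattern of length $m$ can be matched in a stream of length $n$, with high probability, using $O(\log n\log m)$ bits. The known lower bound was $\Omega(\log m)$. We show that neither bound is tight. For $n\ge 2m$ at most quasi-polynomial in $m$, the space complexity is
$$\Theta\!\left(\frac{\log n\,\log m}{\log\log m}\right).$$
Both proofs treat overlaps scale by scale, as does the count of period sets by Rivals, Sweering and Wang.

## 1. Introduction

A pattern $P$ of length $m$ is preprocessed and then discarded. A text $T$ of length at most $n$, fixed independently of the algorithm's coins, arrives one symbol at a time. After each symbol, the algorithm must say whether the last $m$ symbols equal $P$. Its *space* is the worst-case number of bits held after preprocessing, including everything retained about $P$. Throughout, the alphabet has size $n^{O(1)}$, logarithms are binary, and $m\le n$ is sufficiently large.

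### Previous results

Porat and Porat [12] achieved $O(\log n\log m)$ bits. Ergün, Jowhari and Sağlam [6] obtained the same space with one-pass preprocessing, and Breslauer and Galil [3] obtained it with constant time per symbol.

Clifford, Jalsenius, Porat and Sach [4] gave an $\Omega(\log m)$ lower bound and listed the gap among their open problems. They noted that the one-way communication complexity of comparing two strings cannot close it. To my knowledge, neither bound has been improved in this model.

### New results

**Theorem 1.** For every constant $a>0$, there is a streaming pattern matching algorithm that uses $O(\log n\log m/\log\log m)$ bits, including its random seeds, and whose answers are all correct with probability at least $1-n^{-a}$. It takes $(\log n)^{O(1)}$ time per symbol, after expected polynomial-time preprocessing.

**Theorem 2.** Let $n\ge2m$ and $\log n\le(\log m)^{O(1)}$. Suppose an algorithm for the binary alphabet satisfies one of the following on every input:

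- **(a)** each individual answer is wrong with probability at most $1/n$; or
- **(b)** $n\ge m^2$, and with probability at least $2/3$ all answers are correct.

Then it uses $\Omega(\log n\log m/\log\log m)$ bits. This holds even with unlimited computation, a free clock and a free read-only random string.

For $2m\le n\le m^{O(1)}$, matching with high probability therefore takes exactly $\Theta(\log^2m/\log\log m)$ bits.

As in [4, 12], our algorithm preprocesses the pattern offline. The lower bound also covers one-pass preprocessing. We do not determine the complexity when each individual answer may be wrong with constant probability.

### Overview

Rivals, Sweering and Wang [13] count period sets by separating irreducible periods from those obtained by forward propagation. Each irreducible period halves the relevant scale, and propagated periods cost nothing. They deduce that the set of overlaps between two words of length $m$ takes $(\frac12+o(1))\log^2m$ bits to describe.

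We make a similar separation with scale ratios larger than two (Lemma 4). By their count, an algorithm as small as ours cannot store the current overlaps of text and pattern. We first reduce to patterns of length about $2^{\sqrt{\log m}}$, whose overlap structure is cheap to store. We then show that $O(1)$ fingerprints suffice for each polylogarithmic factor of scale. Conversely, the lower bound places one unresolved overlap at each such scale and proves that each costs a fingerprint.

The underlying periodicity facts are classical [7], and matching successively longer prefixes goes back to [12].

## 2. Ladders of prefixes

Write $T(s,t]$ for the symbols in positions $s+1,\dots,t$. A word $U$ *ends at* $t$ if $T(t-|U|,t]=U$. Let $\operatorname{per}(U)\in[1,|U|]$ be the smallest period of $U$.

Let $U$ be a nonempty proper prefix of $U'$. Cutting $U'$ at the end of every occurrence of $U$ gives
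$$U'=U\,D_1\cdots D_r\,E. \tag{1}$$
We call the $D_j$ the *pattern pieces* and $E$ the *tail*. The tail may be empty, and $r$ may be zero. The pieces are a form of return words [5].

**Observation 3.** Cut the text read up to time $t$ at every end of $U$. Then $U'$ ends at $t$ if and only if there are at least $r+1$ cuts, the last $r$ stretches between consecutive cuts are $D_1,\dots,D_r$, and the text after the last cut is $E$.

Sufficiency follows by concatenation. For necessity, suppose $T(s,t]=U'$. Every cut in $[s+|U|,t]$ comes from an occurrence of $U$ inside this copy of $U'$, so these are exactly the cuts in (1).

**Lemma 4.** For every nonempty word $Q$ and integer $K\ge2$, there are prefixes $U_0,\dots,U_d=Q$ of increasing lengths, with $|U_0|=1$ and $d\le2\lceil\log_K|Q|\rceil$, such that each step $U_i\to U_{i+1}$ has one of two types.

- **Sparse step.** Here $|U_{i+1}|=\min(K|U_i|,|Q|)$. There are $r<2K$ pieces, each longer than $|U_i|/2$.
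- **Run step.** There is a word $D$ such that every piece equals $D$, and $U_i$ is a suffix of $D^{2K}$.

*Proof.* Suppose $U_i\ne Q$, and let $p=\operatorname{per}(U_i)$. Distinct occurrences of $U_i$ are at least $p$ apart. If $p>|U_i|/2$, take a sparse step, whose properties follow immediately. In particular, the first step is sparse.

Otherwise, let $U_{i+1}$ be the shortest longer prefix of $Q$ without period $p$, or $Q$ if there is none. An occurrence of $U_i$ cannot end at the symbol that breaks the period, because $|U_i|>p$. In the periodic part, occurrences appear at all shifts divisible by $p$, and there is no room for others. Hence every piece equals the length-$p$ suffix $D$ of $U_i$.

We claim that the next step, if any, is sparse. Put $L=|U_{i+1}|\ge2p+1$, so that $Q[L]\ne Q[L-p]$. If $U_{i+1}$ had a period $q\le L/2$, then $p+q<L$ and
$$Q[L]=Q[L-q]=Q[L-q-p]=Q[L-p],$$
a contradiction.

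Every run step is therefore preceded by a sparse step. This gives the bound on $d$. For a run step it also gives
$$p\ge\operatorname{per}(U_{i-1})>|U_{i-1}|/2\ge|U_i|/(2K),$$
so $U_i$ is a suffix of $D^{2K}$. ∎

## 3. Reduction to short patterns

Let $\mathbb F=\mathrm{GF}(2^w)$, where $w=\Theta(\log n)$ is at least $(a+7)\log n$ and large enough to embed the alphabet in $\mathbb F$. A *register* is $w$ bits.

For uniformly random $\rho\in\mathbb F$, we use the Karp–Rabin fingerprint [9] defined by
$$\varphi(\text{empty word})=1,\qquad \varphi(Uz)=\rho\,\varphi(U)+z .$$
Distinct words give distinct polynomials in $\rho$, even if their lengths differ. Two distinct words of length at most $L$ thus collide with probability at most $L2^{-w}$.

Put $\ell=\lceil\sqrt{\log m}\,\rceil$ and $M=2^\ell$.

**Proposition 5.** A pattern over $\mathbb F$ of length at most $M$ can be matched in a stream of length at most $n$ using $O(\ell/\log\ell)$ registers and $w^{O(1)}$ time per symbol. The probability of any error is at most $n^22^{-w}$. Preprocessing takes expected polynomial time.

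*Proof of Theorem 1 from Proposition 5.* Apply Lemma 4 to $P$ with ratio $M/2$. There are $O(\ell)$ steps, and each sparse step has fewer than $M$ pieces.

Ends of $U_0$ are detected directly. Stage $i$ receives a signal whenever $U_i$ ends, and signals the ends of $U_{i+1}$ using Observation 3. It maintains the fingerprint of the text since the last signal and compares it with $\varphi(E)$. It checks the last $r$ stretches as follows.

- In a run step, it counts consecutive stretches with fingerprint $\varphi(D)$.
- In a sparse step with $r\ge1$, it feeds the fingerprint of each completed stretch, as one symbol, to an independent instance of Proposition 5 for the pattern $\varphi(D_1)\cdots\varphi(D_r)$.

The total space is $O(\ell^2/\log\ell)=O(\log m/\log\log m)$ registers.

Except with probability $4n^52^{-w}$, the map $\varphi$ is injective on the substrings of $P$ and $T$. The input that an instance receives when all earlier stages are correct depends only on $P,T,\varphi$, and not on that instance's coins. A union bound gives total error at most $(4n^5+O(\ell)n^2)2^{-w}\le n^{-a}$. ∎

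## 4. Proof of Proposition 5

Let $Q$ be the pattern, with $2\le|Q|\le M$; length one is trivial. Start a new copy of the procedure below every $M$ symbols, run each copy for $2M$ symbols, and report a match if any copy does. Every occurrence lies within the block of some copy. It thus suffices to treat a text $T$ of length at most $2M$, with error probability $2^{O(\ell)-w}\le n2^{-w}$.

Apply Lemma 4 to $Q$ with $K=\lfloor\ell^{1/3}\rfloor$. There are $d=O(\ell/\log\ell)$ steps, which we call *levels*. We will use $O(1)$ registers per level and $O(K^2)$ further registers.

A sparse level cannot afford full fingerprints of all its pieces, so it recognises them by short names. Names can be misleading, but only for a few distinct strings. Local checksums detect these mistakes. One global sketch later allows us to decide whether a mistake lay inside an alleged occurrence or just before it.

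### 4.1 Names and marks

Choose a fresh fingerprint $\varphi$. The following event fails with probability $2^{O(\ell)-w}$.

**(E1)** The map $\varphi$ is injective on the set of all substrings of $Q$ and $T$.

Let $\mathcal S$ and $\mathcal T$ be the sets of fingerprints of substrings of $Q$ and $T$, respectively. Then $|\mathcal S|\le M^2$ and $|\mathcal T|\le4M^2$.

Put $c=\lceil w/K\rceil$. Since $c=\Omega(\ell^{5/3})$, we have $4M^4\le2^{c/2}$. Choose a uniformly random polynomial over $\mathbb F$ of degree less than $4K$, and let $g(z)$ be the first $c$ bits of its value at $z$. During preprocessing, resample until $g$ is injective on $\mathcal S$. Each attempt succeeds with probability at least $1/2$.

An *impostor* is an element $z\in\mathcal T\setminus\mathcal S$ such that $g(z)=g(x)$ for some $x\in\mathcal S$, called its *partner*.

**(E2)** There are fewer than $2K$ impostors.

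By $4K$-wise independence, with a factor two for the resampling, (E2) fails with probability at most
$$2(4M^4)^{2K}2^{-2Kc}\le2^{1-w}.$$
Assume (E1) and (E2) from now on. Let $V$ be the $\mathrm{GF}(2)$-span of the impostors and their partners, so $|V|\le2^{4K}$. The algorithm does not know $V$.

The *name* of a string $U$ is $(|U|,g(\varphi(U)))$. We define marks in increasing order of level. Time $t$ is a *$0$-mark* if $T[t]=Q[1]$. The stretches of text between consecutive $i$-marks are the *$i$-pieces*. With $D_1,\dots,D_r,E$ as in (1) for step $i$, time $t$ is an *$(i+1)$-mark* if:

1. there are at least $r+1$ $i$-marks up to time $t$;
2. the last $r$ $i$-pieces agree with $D_1,\dots,D_r$, in name for a sparse step and in fingerprint for a run step;
3. the text since the last $i$-mark has fingerprint $\varphi(E)$.

The earliest of the last $r+1$ $i$-marks is the *parent* of the new mark. It lies at $t-|U_{i+1}|+|U_i|$, so by induction every $i$-mark is at least $|U_i|$. An $i$-mark is *genuine* if $U_i$ ends there.

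**Lemma 6.** Every end of $U_i$ is an $i$-mark. If $t$ is an $i$-mark and $T(t-|U_i|,t]$ is a substring of $Q$, then the mark is genuine.

*Proof.* Both claims hold for $i=0$. Assume them for $i$.

Suppose $T(s,t]=U_{i+1}$. By induction, the $i$-marks in $[s+|U_i|,t]$ are exactly the ends of $U_i$. Observation 3 shows that $t$ is an $(i+1)$-mark.

Now suppose $t$ is an $(i+1)$-mark and $T(t-|U_{i+1}|,t]$ is a substring of $Q$. Its parent is genuine by induction. Its $r$ pieces are substrings of $Q$, so they equal $D_1,\dots,D_r$, by (E1) and the injectivity of $g$ on $\mathcal S$. Its tail equals $E$ by (E1). ∎

At a sparse level, call an $i$-piece $\pi$ *listed* if it has the name of a pattern piece of that step. Let $h(\pi)$ be its fingerprint, and let $x(\pi)$ be the fingerprint of that pattern piece. The *error* of $\pi$ is
$$e(\pi)=h(\pi)-x(\pi).$$
Call $\pi$ *wrong* if $e(\pi)\ne0$. In that case $h(\pi)$ is an impostor with partner $x(\pi)$. Thus all errors lie in $V$. The definition of marks gives:

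> **(G)** An $(i+1)$-mark is genuine if and only if its parent is genuine and, for a sparse step, none of its $r$ pieces is wrong.

**Lemma 7.** At most $4K$ levels have a wrong piece.

*Proof.* By (E1), an impostor determines a string and hence a length. A listed piece at level $i$ has length strictly between $|U_i|/2$ and $|U_{i+1}|$. For sparse levels $i<i'<i''$,
$$|U_{i''}|\ge K|U_{i'}|\ge2|U_{i+1}|,$$
so the length ranges of $i$ and $i''$ are disjoint. Each impostor therefore affects at most two levels. ∎

### 4.2 Telescoping weights

The following checksums are in the spirit of offline memory checking [2].

Choose $\gamma\in\mathbb F$ uniformly and independently. Marks, pieces, errors and $V$ do not depend on $\gamma$. Give an $i$-piece ending at time $t$ the *stamp* $\theta(\pi)=dt+i$. Stamps are distinct across all levels and less than $3dM$.

Let $I$ be a sequence of consecutive pieces at one sparse level. For listed $\pi\in I$, put
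$$\lambda_I(\pi)=\gamma^{\theta(\pi)}-\gamma^{\theta(\pi^-)},$$
where $\pi^-$ is the previous piece of $I$ with the same name. Omit the second term if there is no such piece. Write $\lambda(\pi)$ when $I$ is the whole history of the level. All sums over pieces below range over listed pieces.

For any function $\psi:\mathbb F\to\mathbb F$, telescoping gives
$$\sum_{\pi\in I}\lambda_I(\pi)\,\psi(x(\pi))
=\sum_{\substack{\pi\text{ last of its}\\ \text{name in }I}}\gamma^{\theta(\pi)}\psi(x(\pi)). \tag{2}$$

A nontrivial linear combination of the weights of distinct pieces is a nonzero polynomial in $\gamma$, because the largest stamp with a nonzero coefficient cannot cancel. Such a combination vanishes with probability at most $3dM2^{-w}$. We use this for two more events.

**(E3)** For every $I$ with at most $4K$ pieces, the $\mathrm{GF}(2)$-linear map
$$(v_\pi)\longmapsto\sum_{\pi\in I}\lambda_I(\pi)v_\pi$$
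is injective on vectors with entries in $V$.

There are at most $4dM^2$ choices of $I$, and at most $2^{16K^2}$ vectors for each. So (E3) fails with probability $2^{O(\ell)-w}$.

Next define
$$f_t(z)=\sum_{\pi\text{ wrong},\ h(\pi)=z}\lambda(\pi)
-\sum_{\pi\text{ wrong},\ x(\pi)=z}\lambda(\pi), \tag{3}$$
using pieces from all sparse levels that have ended by time $t$. The first sum can be nonempty only if $z$ is an impostor, and the second only if $z$ is a partner. In particular, they are never both nonempty.

**(E4)** For all $t,z$, we have $f_t(z)\ne0$ whenever one of the sums in (3) is nonempty.

There are at most $8MK$ relevant pairs $(t,z)$, so (E4) also fails with probability $2^{O(\ell)-w}$.

It remains to give a procedure that is correct whenever (E1)–(E4) hold.

### 4.3 Local checks

Fix a sparse level $i$ with $r\ge1$, and number its pieces $1,2,\dots$. Open a *window* at each of the pieces $1,r+1,2r+1,\dots$, and keep it for $2r$ pieces. A window whose pieces so far form $I$ stores
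$$C_I=\sum_{\pi\in I}\lambda_I(\pi)h(\pi).$$
The level keeps the names and end times of its last $2r$ pieces, which suffice to compute the weights. Once a level is *alarmed*, as defined below, it opens a window at every subsequent piece.

Preprocessing stores one value $A_i$: the right side of (2) for $\psi(z)=z$, when the text is $Q$ and $I$ consists of its first $r$ $i$-pieces.

Suppose an $(i+1)$-mark occurs at time $t$, and put $s=t-|U_{i+1}|$. Take the most recently opened window $I$ that contains all $r$ pieces of the mark. One exists by the opening schedule. These $r$ pieces carry every listed name, at the same positions as in $Q$ shifted by $s$. By (2), we can therefore compute the *residue*
$$C_I-\gamma^{ds}A_i=\sum_{\pi\in I}\lambda_I(\pi)e(\pi). \tag{4}$$
There are three cases.

1. **The residue is zero.** By (E3), none of the $r$ pieces is wrong.
2. **The residue is nonzero and $I$ has exactly $r$ pieces.** One of these pieces is wrong.
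3. **The residue is nonzero and $I$ is longer.** Alarm the level and store a *ticket*. The ticket consists of $i$, the residue, and the names and end times of the pieces in $I$. Say that it *passes* if none of the last $r$ pieces of $I$ is wrong. We decide this later.

Only levels with a wrong piece can be alarmed. Suppose a level is first alarmed when its last piece has number $b$. Any mark whose last piece has number at least $b+r$ then has a window consisting of exactly its $r$ pieces, so case 3 does not arise. Each piece is the last piece of at most one mark, since the tail has fixed length. The level therefore issues at most $r<2K$ tickets. By Lemma 7, **there are at most $8K^2$ tickets in total**.

Give each mark a *label*, which is either FALSE or a set of tickets. We maintain the following invariant.

> A mark is genuine if and only if its label is not FALSE and every ticket in its label passes.

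A $0$-mark has the empty label. Any other mark inherits its parent's label, except that case 2 changes it to FALSE and case 3 adds the new ticket. A FALSE label stays FALSE. The invariant follows from (G).

We must be able to retrieve the parent's label. At a sparse level, it suffices to retain the labels of the last $2K$ marks.

At a run level, consider the current maximal run of marks separated by pieces equal to $D$. Retain its length and the labels of its first $2K$ marks. The parent belongs to this run. If it is not among the first $2K$ marks, then $D^{2K}$ ends there. It is then genuine by Lemma 4, and we use the empty label for it.

### 4.4 Deciding the tickets

Maintain $8K$ global registers
$$G_j=\sum_\pi\lambda(\pi)h(\pi)^j\qquad(0\le j<8K),$$
summing over all listed pieces so far at all sparse levels, with $0^0=1$. To compute the weights, keep a table of the last end time of each listed name at each level. Preprocessing runs the same computation on the text $Q$ and stores the final table and the final values $G_j^Q$.

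At a time that is not a $d$-mark, answer no. This is correct by Lemma 6.

At a $d$-mark $t$, put $s=t-|Q|$. If the mark is genuine, Lemma 6 shows that the $i$-marks in $[s+|U_i|,t]$ are exactly those of $Q$, shifted by $s$. Every listed name occurs among the pieces between them. Hence the current table equals the stored table shifted by $s$. If this equality fails, or the label is FALSE, we correctly answer no.

Otherwise, apply (2) with $\psi(z)=z^j$ at every sparse level. The tables agree and the text $Q$ has no wrong pieces, so
$$H_j:=G_j-\gamma^{ds}G_j^Q
=\sum_\pi\lambda(\pi)\bigl(h(\pi)^j-x(\pi)^j\bigr)
=\sum_z f_t(z)z^j .$$

The support of $f_t$ has fewer than $4K$ elements, and we recover it by Prony's method. By the Vandermonde determinant, a polynomial $\Lambda(Y)=\sum_u\Lambda_uY^u$ of degree less than $4K$ vanishes on this support if and only if
$$\sum_u\Lambda_uH_{j+u}=0\qquad(0\le j<4K).$$
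Linear algebra finds the monic solution of least degree, whose roots are exactly the support. Berlekamp's trace method [1] finds these roots by taking gcds with $\operatorname{Tr}(\beta Y)\bmod\Lambda$, for $\beta$ in a basis of $\mathbb F$.

Let $V'$ be the $\mathrm{GF}(2)$-span of the support. Then $V'\subseteq V$, and by (E4) it contains every error so far.

For each ticket in the label, solve (4) for the unknowns $e(\pi)\in V'$. This is a binary linear system with at most $16K^2$ unknown bits. The true errors solve it, and by (E3) they are its only solution. We thus learn whether each ticket passes. Answer yes exactly when all of them do. The label invariant shows that this answer is correct.

### 4.5 Resources

A level that is not alarmed stores:

- $O(1)$ fingerprints and checksums, including that of the text since its last mark;
- $O(K)$ names, times and counters, taking $O(K(c+\ell))=O(w)$ bits;
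- $O(K)$ labels, stored as bit vectors, taking $O(K^3)=O(w)$ bits.

At most $4K$ levels are alarmed, and each needs $O(K)$ extra registers for windows. Each ticket takes $O(w)$ bits. The polynomial defining $g$ and the global sums take $O(K)$ registers. The computations in Section 4.4 take $O(K^2)$ registers and $w^{O(1)}$ time.

The total is $O(d+K^2)=O(\ell/\log\ell)$ registers. If a storage bound would be exceeded, or decoding fails, the copy gives up. This happens only outside (E1)–(E4), so the space bound holds in the worst case. Proposition 5 and Theorem 1 follow. ∎

## 5. The lower bound

This section uses its own notation. Let $\omega$ be the algorithm's random string. A *configuration* consists of the memory contents and the clock. Given $\omega$, transitions and answers are deterministic. We add an absorbing configuration $\bot$ that gives no answers. An algorithm using $S$ bits has at most $2^s$ configurations, where $s=S+\lceil\log(n+1)\rceil+1$.

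We use the averaging argument for augmented indexing [10], the idea of exploiting small error by testing all values [8], and protocols that may abort [11]. The additional difficulty here is that the text contains long prefixes of the pattern, from which the algorithm can relearn information. The repeated rounds in our construction and Step 2 of the proof address this.

### 5.1 The hard distribution

Fix positive integers $v,B,k$ with
$$v(2B)^{2k}\le m. \tag{5}$$
We define random *items* and *scripts* recursively. The level-$0$ script is empty. For $i\ge1$:

- A level-$i$ item is a pair $(y,L)$, where $y$ is uniform in $\{0,1\}^v$ and $L$ is an independent level-$(i-1)$ script.
- A level-$i$ script is a tuple $(t,R_1,\dots,R_t)$, where $t$ is uniform in $\{1,\dots,B\}$ and the $R_u$ are independent level-$i$ items.

Let $X=(X_{i,u})_{1\le i\le k,\,1\le u\le B}$ consist of independent items, with $X_{i,u}$ of level $i$, independent of $\omega$. Order the indices lexicographically, and write $X_{<(i,u)}$ for the items before $X_{i,u}$.

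Given $X$, we encode items and scripts as binary strings. The empty script encodes the empty string. Let $Z_{i,u}$ be the concatenation of the encodings of the items in $X_{<(i,u)}$. At level $i$, put
$$\langle(y,L)\rangle=y\langle L\rangle,\qquad
\langle(t,R_1,\dots,R_t)\rangle=Z_{i,1}\langle R_1\rangle\cdots Z_{i,t}\langle R_t\rangle .$$
We call $Z_{i,u}\langle R_u\rangle$ *round $u$*. The encoding of a given level-$i$ item uses only levels of $X$ below $i$, so the recursion is well founded.

The pattern $P(X)$ is the concatenation of all the $\langle X_{i,u}\rangle$ in order, padded with zeros to length $m$. Each round thus consists of a prefix of the pattern followed by a fresh item in place of the correct next item.

To check lengths, put $b_i=v(4B^2)^{i-1}$. If level-$j$ items have length at most $b_j$ for all $j\le i$, then level-$i$ scripts have length at most $B^2\sum_{j\le i}b_j\le2B^2b_i$. Level-$(i+1)$ items then have length at most $v+2B^2b_i\le b_{i+1}$. By induction and (5), both the unpadded pattern and every level-$k$ script are shorter than $m$.

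**The main experiment.** Draw an independent level-$k$ script $L_k$ and feed $\langle L_k\rangle$ to the algorithm. For $i=k,\dots,1$, let $t_i$ be the number of rounds of $L_i$, and let $(y_i,L_{i-1})$ be its last item. Every $\langle L_i\rangle$ is a suffix of the text.

**The tests.** For each $i$, we define two other random texts. Start with $\langle L_k\rangle$ and delete its suffix $y_i\langle L_{i-1}\rangle$. The result ends with $Z_{i,t_i}$. Write $X_{i,t_i}=(x,L')$. Append $y\langle L'\rangle$, followed by the part of $P(X)$ after its $(i,t_i)$ item.

In the *positive test*, $y=x$. In the *negative test*, $y$ is uniform among the other $2^v-1$ values. Each test has length between $m$ and $2m$. The correct final answer is yes for the positive test and no for the negative test, regardless of any preceding text.

### 5.2 Every scale costs a fingerprint

**Proposition 8.** Let the initial configuration be jointly distributed with $(\omega,X)$ in any way, and let the scripts and test choices be independent of all three. Suppose that:

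- the initial configuration is $\bot$ with probability at most $1/3$;
- in each of the $2k$ tests, a wrong final answer is given with probability at most $\delta$, where $2^v\delta\le1/40$;
- $B\ge200s$.

Then $s\ge k(v/2-2)$.

*Proof.* Let $\sigma$ be the final configuration in the main experiment, and put $W=(\omega,X)$. Fix $i$, and abbreviate $t=t_i$, $y=y_i$ and $L=L_{i-1}$. Let $\tau$ be the configuration just before the suffix $\langle L_i\rangle$. The script $L_i$ is independent of $(W,\tau)$.

**Step 1: decoding with the help of $\tau$.** We show that
$$I(\sigma;y\mid W,t,L,\tau)\ge v/2-1. \tag{6}$$

Put $C=(\omega,t,\tau,X_{<(i,t)})$. Let $\nu$ be the law of a level-$i$ item, and let $\nu_C$ be the law of $X_{i,t}$ given $C$. Since $t$ is uniform and independent of $(W,\tau)$, the chain rule gives
$$\mathbb E\,D_{\mathrm{KL}}(\nu_C\Vert\nu)
=\frac1B\sum_{u=1}^B I(X_{i,u};\tau\mid\omega,X_{<(i,u)})\le\frac sB .$$

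Call an item $R$ *plausible* if $\nu_C(R)\ge\nu(R)/2$. The $\nu$-measure of the implausible items is at most twice the total variation distance between $\nu_C$ and $\nu$. The item $(y,L)$ has law $\nu$ and is independent of $C$. By Pinsker's and Jensen's inequalities,
$$\Pr[(y,L)\text{ is implausible}]\le\sqrt{2s/B}\le1/10 .$$

Given $(C,L,\sigma)$, a decoder performs the following *trial* for each $x$ such that $(x,L)$ is plausible. It samples $X'$ from the law of $X$ conditioned on $C$ and on $X_{i,t}=(x,L)$. It then runs the algorithm from $\sigma$ on the part of $P(X')$ after its $(i,t)$ item. If exactly one trial ends with the answer yes, the decoder outputs that $x$.

Call a trial *wrong* if it answers no when $x=y$, or yes when $x\ne y$. Let $p(C,x,L,y)$ be the probability of this event given $(C,L,y)$.

We compare trials with tests. Let $\xi$ be the configuration just before the last item $y\langle L\rangle$. It is a function of $C$ and the first $t-1$ items of $L_i$. Given $C$, the variables $\xi$, $X$ and $(y,L)$ are therefore mutually independent.

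Now condition a level-$i$ test on $C$, on $X_{i,t}=(x,L)$, and on the inserted value $y$. Both this test and the trial draw $\xi$ from its law given $C$, read $y\langle L\rangle$, and then read the remainder of an independently drawn pattern with the same conditional law. Their error probabilities are equal. Summing over plausible $(x,L)$, the positive and negative tests give
$$\mathbb E_C\sum_{(x,L)}\nu_C(x,L)\,p(C,x,L,x)\le\delta,$$
$$\mathbb E_C\sum_{(x,L)}\nu_C(x,L)\sum_{y\ne x}p(C,x,L,y)\le(2^v-1)\delta .$$

For plausible $(x,L)$ and any $y$, we have $\nu(y,L)=\nu(x,L)\le2\nu_C(x,L)$. The expected number of wrong trials is thus at most $2\cdot2^v\delta\le1/20$.

The decoder outputs $y$ unless the initial configuration is $\bot$, the item $(y,L)$ is implausible, or some trial is wrong. Its failure probability is at most
$$\tfrac13+\tfrac1{10}+\tfrac1{20}<\tfrac12 .$$
Fano's inequality gives $H(y\mid C,L,\sigma)\le1+v/2$. The tuple $(W,t,L,\tau)$ determines $(C,L)$ and is independent of $y$, so (6) follows.

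**Step 2: removing $\tau$.** The configuration can lose at most $s$ bits of information about $\tau$ over all $B$ rounds. We use this to show that $\tau$ helps little in a random round.

Generate $L_i$ by drawing $B$ items $R_u=(y^{(u)},L^{(u)})$ and keeping the first $t$. Let $\sigma_u$ be the configuration after $u$ rounds, starting from $\sigma_0=\tau$. Put $\alpha_u=I(\sigma_u;\tau\mid W)$, so $0\le\alpha_u\le s$.

The item $R_u$ is independent of $(W,\tau,\sigma_{u-1})$, and $\sigma_u$ is a function of $(W,\sigma_{u-1},R_u)$. Hence
$$I(\sigma_u;\tau\mid W,R_u)\le\alpha_{u-1},$$
$$I(\sigma_u;\tau\mid W,L^{(u)})=I(\sigma_u,L^{(u)};\tau\mid W)\ge\alpha_u .$$
Expanding $I(\sigma_u;y^{(u)},\tau\mid W,L^{(u)})$ in its two orders gives
$$\begin{aligned}
&I(\sigma_u;y^{(u)}\mid W,L^{(u)},\tau)-I(\sigma_u;y^{(u)}\mid W,L^{(u)})\\
&\qquad=I(\sigma_u;\tau\mid W,R_u)-I(\sigma_u;\tau\mid W,L^{(u)})
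\ \le\ \alpha_{u-1}-\alpha_u .
\end{aligned}$$
Average over $u$. The right side telescopes to at most $s/B\le1$. Together with (6), this yields
$$I(\sigma;y_i\mid W,t_i,L_{i-1})\ge v/2-2. \tag{7}$$

**Step 3: adding the levels.** The script $L_i$ determines $(L_{i-1},t_i,y_i)$. By (7),
$$H(\sigma\mid W,L_{i-1})-H(\sigma\mid W,L_i)\ge v/2-2 .$$
Summing over $i=1,\dots,k$ and using $H(\sigma)\le s$ proves the proposition. ∎

### 5.3 Proof of Theorem 2

We may assume $S\le\log^2n$, so $s\le2\log^2n$. Choose
$$v=\left\lfloor\tfrac14\log n\right\rfloor,\qquad
B=\lceil400\log^2n\rceil,\qquad
k=\left\lfloor\frac{\log(m/v)}{2\log(2B)}\right\rfloor .$$
Then (5) holds and $B\ge200s$. Since $\log n\le(\log m)^{O(1)}$, we have $k=\Theta(\log m/\log\log m)$.

In case (a), start from the configuration produced by preprocessing $P(X)$. Proposition 8 applies with $\delta=1/n$.

In case (b), put $J=\lfloor n/(2m)\rfloor\ge\sqrt n/3$. Consider a text made of $J$ tests for the same $X$. Each test has a uniformly random one of the $2k$ types and uses fresh randomness. Choose $j$ uniformly from $\{0,\dots,J-1\}$. Take as the initial configuration the one reached after $j$ tests, replaced by $\bot$ if any answer so far was wrong. It is $\bot$ with probability at most $1/3$.

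The events "the first wrong answer occurs in test $j+1$" are disjoint, and their total probability is at most $1/3$. From our initial configuration, a test of random type therefore ends with a wrong answer with probability at most $1/(3J)$. For each fixed type, this probability is at most
$$\delta=\frac{2k}{3J}\le\frac{2k}{\sqrt n}.$$
For large $m$ we have $2^v\delta\le1/40$, so Proposition 8 applies again.

In both cases,
$$S\ge k(v/2-2)-O(\log n)=\Omega\!\left(\frac{\log n\,\log m}{\log\log m}\right).\qquad∎$$
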